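\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsfonts, amsthm, bm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{Kthm}{Kirszbraun's Theorem}
\newtheorem*{Dthm}{Dvoretzky's Theorem}

\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\vc}{\bm{c}}
\newcommand{\ve}{\bm{e}}
\newcommand{\vm}{\bm{m}}
\newcommand{\vs}{\bm{s}}
\newcommand{\vu}{\bm{u}}
\newcommand{\vv}{\bm{v}}
\newcommand{\vx}{\bm{x}}
\newcommand{\vy}{\bm{y}}

\begin{document}
\title[The Steiner Ratio in Large Dimension]{The Steiner Ratio of Euclidean and Minkowski Spaces of Large Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a 1976 conjecture of F.\ R.\ K.\ Chung and E.\ N.\ Gilbert \cite{CG}:
In a Euclidean space of any dimension, a shortest network connecting a finite
set of points is at least $\sqrt3/(4-\sqrt2)=0.6698\ldots$ times as long as a
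minimal spanning tree.
The constant is best possible, and is the Steiner ratio of Hilbert space.
We deduce that the largest Steiner ratio of an $n$-dimensional Minkowski space
converges to this constant, and that the Steiner ratios of infinite-dimensional
Banach spaces are exactly the numbers in $[1/2,\sqrt3/(4-\sqrt2)]$.
\end{abstract}
\maketitle

\section{Introduction}
Lawlor and Morgan \cite{LM} characterized the branch points (Steiner points) of
shortest networks in a smooth Minkowski space by conditions on sums of unit
vectors.
The extremal problems raised by these conditions were studied by F\"uredi,
Lagarias and Morgan \cite{FLM} and by Swanepoel \cite{Sw}.
They are local problems, concerned with whether a network can be shortened near
one vertex.
The corresponding global problem, due to Gilbert and Pollak \cite{GP}, asks how
much length Steiner points can save altogether.
The saving is measured by the Steiner ratio, the infimum of the length of a
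shortest network divided by that of a minimal spanning tree.
Surveys are given in \cite{Ci} and \cite{DLNP}.

Chung and Gilbert \cite{CG} conjectured that the best lower bound for this ratio
valid in all Euclidean spaces is $\sqrt3/(4-\sqrt2)=0.6698\ldots$.
The best earlier bound known to us is $0.615$, due to Du \cite{Du}.
Here we prove the conjecture (theorem \ref{mainth}), and use it to find the
limiting range of the Steiner ratio over all Minkowski spaces of a given large
dimension (theorem \ref{rangeth}).

\section{Preliminaries}
All spaces are real.
A {\it Minkowski space} is a finite-dimensional normed space.
We write $\ell_p^n$ for $\mathbb{R}^n$ with the $p$-norm, and
$\ve_1,\dots,\ve_n$ for its standard basis.
Euclidean spaces are counted among the Hilbert spaces, and $\norm{\cdot}$ always
denotes a Hilbert space norm.

Let $X$ be a finite set in a normed space $(V,\Phi)$.
A {\it network} connecting $X$ is a finite tree whose vertices are placed at
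points of $V$, not necessarily distinct, among which are all the points of $X$.
Its length is the sum of $\Phi(\vx-\vy)$ over its edges $\vx\vy$.
Let $L(X)$ be the infimum of these lengths, and let $M(X)$ be the length of a
{\it minimal spanning tree}, that is, a shortest tree with vertex set $X$.
If $X$ is a list with repetitions, $L(X)$ refers to the underlying set.
The {\it Steiner ratio} of $V$ is
$$\rho(V)=\inf\{L(X)/M(X) \mid X\subseteq V,\ 2\leq|X|<\infty\}.$$
Walking around a network shows that $M(X)\leq 2L(X)$, so $\rho(V)\geq 1/2$.
If $W$ is a subspace of $V$, then $\rho(V)\leq\rho(W)$.
If two norms satisfy $\Phi\leq\Phi'\leq K\Phi$, then their Steiner ratios differ
by a factor of at most $K$.

In a Hilbert space the nearest point map onto the convex hull of $X$ does not
increase distances, and a network never needs more than $2|X|$ vertices.
Hence $L(X)$ is attained by a network inside the convex hull of $X$.
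In particular, we may always work in a finite-dimensional subspace.
We use two classical theorems, the first of which is from \cite{K}.

\begin{Kthm}
Let $V$ and $W$ be Euclidean spaces.
Every $1$-Lipschitz map from a subset of $V$ to $W$ extends to a $1$-Lipschitz
map from $V$ to $W$.
\end{Kthm}

Applying the extension to the vertices of a network, we find for points in
Hilbert spaces that
\begin{equation}\label{mono}
\norm{\vy_i-\vy_j}\leq\norm{\vx_i-\vx_j}\text{ for all }i,j
\ \Longrightarrow\
L(\vy_1,\dots,\vy_N)\leq L(\vx_1,\dots,\vx_N).
\end{equation}
This way of comparing Steiner trees was used in \cite[section 4]{W}.
The second theorem, from \cite{Dv}, is needed only for theorem \ref{rangeth}.

\begin{Dthm}
Let $k\geq1$ and $\varepsilon>0$.
Every normed space $(V,\Phi)$ whose dimension is infinite, or large enough in
terms of $k$ and $\varepsilon$, has a $k$-dimensional subspace carrying a
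Euclidean norm with $\norm{\vx}\leq\Phi(\vx)\leq(1+\varepsilon)\norm{\vx}$.
\end{Dthm}

\section{Extremal Problems}
Throughout we write
$$\rho_\infty=\frac{\sqrt3}{4-\sqrt2},\qquad \gamma=\sqrt2\,\rho_\infty,
\qquad\text{so that}\qquad \gamma^{-2}=3-\tfrac43\sqrt2 .$$
Gilbert and Pollak \cite{GP} conjectured that $\rho(\ell_2^n)$ is attained by the
vertices of a regular simplex.
Du and Smith \cite{DS} showed that this is false for every $n\geq3$.
Graham and Hwang \cite{GH} proved that $\rho(\ell_2^n)\geq1/\sqrt3=0.577\ldots$
for all $n$, and Du \cite{Du} raised this to $0.615$.
The Chung--Gilbert conjecture (see \cite{DLNP}) states that
$\inf_n\rho(\ell_2^n)=\rho_\infty$.
The constant comes from the following construction in \cite{CG}, for which we
include a short verification.

\begin{theorem}[Chung and Gilbert]\label{simplexth}
If $N\geq2$ is a power of $2$, then $X=\{\ve_1,\dots,\ve_N\}\subseteq\ell_2^N$
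satisfies $L(X)\leq\gamma N$.
Hence $L(X)/M(X)\leq\rho_\infty N/(N-1)$.
\end{theorem}
\begin{proof}
Bisect $\{1,\dots,N\}$ repeatedly into blocks.
For a block $I$, let $\vc_I$ be the centroid of the $\ve_i$ with $i\in I$, and
let $I^+$ be the block of which $I$ is a half.
Put $\vs_I=\vc_I$ if $|I|$ is $1$ or $N$, and otherwise
$$\vs_I=\vc_I+(\vs_{I^+}-\vc_I)/\sqrt2 .$$
Joining each $\vs_I$ with $|I|<N$ to $\vs_{I^+}$ gives a network connecting $X$.

The coordinates of $\vs_I$ are constant on $I$.
Thus $\vs_{I^+}-\vc_{I^+}$ is orthogonal to $\vc_{I^+}-\vc_I$, which has squared
norm $1/(2|I|)$.
By induction from larger blocks to smaller ones,
$$\norm{\vs_{I^+}-\vc_I}^2\leq\frac1{6|I|}+\frac1{2|I|}=\frac2{3|I|}.$$
There are $2^{-j}N$ blocks of size $2^j$, so the network has length at most
$$N\sqrt{2/3}\,\Bigl(1+(1-2^{-1/2})\sum_{j\geq1}2^{-3j/2}\Bigr)=\gamma N.$$
Finally, $M(X)=\sqrt2\,(N-1)$.
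\end{proof}

We prove the matching lower bound by induction on the number of points.
As in Melzak's construction \cite{Me}, two points with a common neighbour in the
network are replaced by one.
We take the new point on the segment between them.

\begin{lemma}\label{mergelm}
Let $\vx_1,\dots,\vx_N$, $N\geq2$, be points in a Hilbert space.
After renumbering them, there are $p\geq q\geq0$ with $p+q=1$ such that
$$L(\vx_1,\dots,\vx_N)\geq\sqrt{1-pq}\,\norm{\vx_1-\vx_2}
 +L(p\vx_1+q\vx_2,\vx_3,\dots,\vx_N).$$
\end{lemma}
\begin{proof}
For $N=2$ take $p=1$.
Let $N\geq3$.
Since edges of length zero are allowed, there is a shortest network whose leaves
are exactly $\vx_1,\dots,\vx_N$ and whose other vertices have degree at least
$3$.
Two leaves, say $\vx_1$ and $\vx_2$, have a common neighbour $\vs$.
Write $\vx_1-\vs=a\vu$ and $\vx_2-\vs=b\vv$ with unit vectors $\vu,\vv$, where we
may assume $0\leq a\leq b$.
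If $b=0$, take $p=1$.
Otherwise put $p=b/(a+b)$, $q=a/(a+b)$, $\vm=p\vx_1+q\vx_2$ and
$\omega=\norm{\vu+\vv}$.
Then
$$\norm{\vm-\vs}=(a+b)pq\omega,\qquad
  \norm{\vx_1-\vx_2}=(a+b)\sqrt{1-pq\omega^2}.$$
The Cauchy--Schwarz inequality gives
$\sqrt{1-pq}\sqrt{1-pq\omega^2}+pq\omega\leq1$, and so
$$\sqrt{1-pq}\,\norm{\vx_1-\vx_2}+\norm{\vm-\vs}\leq a+b.$$
Now replace the edges $\vs\vx_1$ and $\vs\vx_2$ by $\vs\vm$.
\end{proof}

The last inequality is sharp when $\norm{\vu+\vv}=1$.
This is the boundary case of the collapsing condition of \cite{FLM,Sw}, in which
the edges meet at $120^\circ$.

Suppose for a moment that the $\vx_i$ are mutually orthogonal.
They remain so after the replacement, and the next lemma says that
$\gamma\sum_i\norm{\vx_i}$ decreases by no more than the length saved.

\begin{lemma}\label{numlm}
If $a,b,p,q\geq0$ and $p+q=1$, then
$$a+b-\sqrt{p^2a^2+q^2b^2}\leq\gamma^{-1}\sqrt{(1-pq)(a^2+b^2)}.$$
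\end{lemma}
\begin{proof}
By the Cauchy--Schwarz inequality,
$\sqrt{p^2a^2+q^2b^2}\geq p^{3/2}a+q^{3/2}b$.
By the same inequality it is therefore enough to prove
\begin{equation}\label{squares}
(1-p^{3/2})^2+(1-q^{3/2})^2\leq\gamma^{-2}(1-pq).
\end{equation}
Put $\theta=p-q$, so that $1-pq=(3+\theta^2)/4$ and $p^3+q^3=(1+3\theta^2)/4$.
The even function $(1+\theta)^{3/2}+(1-\theta)^{3/2}$ has second derivative at
least $3/2$ on $(-1,1)$, so it is at least $2+\frac34\theta^2$.
Thus the left side of \eqref{squares} is at most
\begin{align*}
2-\frac{2+\frac34\theta^2}{\sqrt2}+\frac{1+3\theta^2}4
 &=\frac34\Bigl(3-\frac43\sqrt2\Bigr)
   +\frac{\theta^2}4\Bigl(3-\frac32\sqrt2\Bigr)\\
 &\leq\gamma^{-2}\,\frac{3+\theta^2}4.\qedhere
\end{align*}
\end{proof}

Together with \eqref{mono}, these lemmas settle the case where all edges of a
minimal spanning tree have the same length.
In general the points form clusters at many scales, and the two points in lemma
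\ref{mergelm} may come from different clusters.
We therefore carry out the induction in a larger class of configurations, those
whose squared distances are the distances in a tree.

Let $T$ be a finite rooted tree, possibly a single point, whose edges are line
segments of positive length.
We regard $T$ as a metric space that includes the interior points of the edges.
We write $d$ for its path metric and $[v,w]$ for the path from $v$ to $w$.
We say that $v$ is {\it below} $w$, and $w$ {\it above} $v$, if $w$ is on the
path from $v$ to the root; $v=w$ is allowed.
A {\it marked tree} is such a $T$ together with a list of points
$v_1,\dots,v_N$, the {\it marks}, such that every point of $T$ has a mark below
it.
Marks may coincide.
The {\it height} $h(v)$ of a point is the largest distance from $v$ to a mark
below it, and $h(T)$ is the height of the root.
Define
$$\Psi(T)=\int_T\frac{dv}{2\sqrt{h(v)}},$$
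where the integral is with respect to length.
It is finite, since on each edge $h$ is at least the distance to the lower end.

Represent $v\in T$ by the indicator function in $L^2(T)$ of the path from $v$ to
the root.
Let $X_T=(\vx_1,\dots,\vx_N)$ be the list of vectors representing the marks.
Then
\begin{equation}\label{model}
\norm{\vx_i-\vx_j}^2=d(v_i,v_j).
\end{equation}
For a star rooted at its centre, with one mark at each leaf, these vectors are
orthogonal and $\Psi(T)=\sum_i\norm{\vx_i}$.

The replacement in lemma \ref{mergelm} can take $X_T$ out of our class.
The main step is to return to the class by decreasing distances, without losing
too much of $\Psi$.

\begin{lemma}\label{treelm}
Let $T$ be a marked tree with marks $v_1,\dots,v_N$, $N\geq2$.
Let $D=d(v_1,v_2)$, and let $p\geq q\geq0$ with $p+q=1$.
There is a marked tree $T'$, with metric $d'$ and marks $m,v_3',\dots,v_N'$, such
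that $h(T')\leq h(T)$ and
\begin{align}
d'(v_i',v_j')&\leq d(v_i,v_j) &&(i,j\geq3),\label{dist1}\\
d'(m,v_i')&\leq p\,d(v_1,v_i)+q\,d(v_2,v_i)-pqD &&(i\geq3),\label{dist2}\\
\Psi(T)-\Psi(T')&\leq\gamma^{-1}\sqrt{(1-pq)D}.\label{loss}
\end{align}
\end{lemma}
\begin{proof}
We first construct $T'$, by replacing the path $P=[v_1,v_2]$ with a tripod.
Parametrize $P$ by length as $z(s)$, $0\leq s\leq D$, with $z(0)=v_1$.
Let $z(A)$ be the point of $P$ nearest to the root, and put $B=D-A$.
The function
$$f(s)=p^2s+q^2(D-s)$$
is affine, with slope $p-q\in[0,1]$.
For $i\geq3$ let $z(s_i)$ be the point of $P$ nearest to $v_i$, and let
$r_i=d(v_i,z(s_i))$.
The right side of \eqref{dist2} is then
\begin{equation}\label{target}
r_i+ps_i+q(D-s_i)-pqD=r_i+f(s_i).
\end{equation}
Let $S$ be the least of $A$ and of those $s_i$ for which $r_i>f(s_i)$.
Put
$$E=A-S,\qquad \lambda=\max\{f(A)-pE,\ p^2S\}.$$
Since $f(A)-pE=f(S)-qE$ and $p^2S\leq f(S)$, we have
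$0\leq\lambda\leq f(S)\leq f(A)$.

Let $Y$ be the tree consisting of three segments $[o,m]$, $[o,u]$ and $[o,w]$,
of lengths $\lambda$, $f(S)-\lambda$ and $f(A)-\lambda$, some of which may be
zero.
Then $d'(m,u)=f(S)$, $d'(m,w)=f(A)$, and
$$E':=d'(u,w)=f(S)+f(A)-2\lambda\leq qE+pE=E.$$
If $E=0$, then $u=o=w$.
If $E>0$, then $E'\geq f(A)-\lambda\geq p^2E>0$.
Define $\varphi:P\to Y$ as follows.
\begin{itemize}
\item For $0\leq s\leq S$, send $z(s)$ to the point of $[m,u]$ at distance $f(s)$
from $m$.
\item Map $[z(S),z(A)]$ onto $[u,w]$ at constant speed.
\item For $A\leq s\leq D$, send $z(s)$ to $w$.
\end{itemize}
This map is $1$-Lipschitz, and
\begin{equation}\label{mdist}
d'(m,\varphi(z(s)))\leq f(s)\qquad(0\leq s\leq D).
\end{equation}
Indeed, equality holds on $[0,S]$ and at $A$, the left side is convex on $[S,A]$,
and $f$ is non-decreasing on $[A,D]$.

The closure of each component of $T\setminus P$ meets $P$ in one point.
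Attach an isometric copy of it to $Y$ at the image of that point, and call the
resulting tree $T'$.
Then $\varphi$ extends to a $1$-Lipschitz map $T\to T'$ which takes
$T\setminus P$ bijectively onto $T'\setminus Y$, preserving length.
Root $T'$ at the image of the root of $T$, so that $w$ is the highest point of
$Y$, and put $v_i'=\varphi(v_i)$ for $i\geq3$.
Now \eqref{dist1} is clear, and \eqref{dist2} follows from \eqref{target} and
\eqref{mdist}.

Every point of $T'$ has a mark below it.
This is clear for the points above $m$.
If $u\neq o$, then $S<A$, so some $s_i$ equals $S$, and $v_i'$ is below all of
$[u,o]$.
Any other point is $\varphi(v)$ for some $v\notin P$ that is not above $z(A)$.
The part of $T$ below such a $v$ misses $P$ and is copied unchanged to $T'$, with
its marks.

Next we compare the height function $h'$ of $T'$ with $h$.
Let $Q$ be the path from $z(S)$ to the root of $T$.
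We claim that
\begin{equation}\label{heights}
h'(\varphi(v))\leq h(v)\qquad\text{for all }v\in(T\setminus P)\cup Q.
\end{equation}
For $v\notin P\cup Q$ we have just seen that equality holds, so let $v\in Q$.
The map $\varphi$ takes $Q$ bijectively onto the path $Q'$ from $u$ to the root
of $T'$.
If $v_i$ is not below $v$, then the path from $v_i$ to the root first meets $Q$
at a point $v^*$ strictly above $v$.
The path from $v_i'$ to the root then first meets $Q'$ at $\varphi(v^*)$, so
$v_i'$ is not below $\varphi(v)$.
Hence each $v_i'$ below $\varphi(v)$ satisfies
$d'(v_i',\varphi(v))\leq d(v_i,v)\leq h(v)$.

It remains to consider the mark $m$.
If $v=z(s)$ with $S\leq s<A$, choose $i$ with $s_i=S$ and $r_i>f(S)$.
Then $v_i$ is below $v$, and by \eqref{mdist},
$$d'(m,\varphi(v))\leq f(S)+s-S\leq d(v_i,v)\leq h(v).$$
If $v$ is above $z(A)$, then both $v_1$ and $v_2$ are below $v$, and
$$d'(m,\varphi(v))=f(A)+d(z(A),v)\leq\max\{A,B\}+d(z(A),v)\leq h(v).$$
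This proves \eqref{heights}, and in particular $h(T')\leq h(T)$.

Now consider the point of $[m,o]$ at distance $r<\lambda$ from $m$.
A mark $v_i'$ below it has $s_i<S$ and $f(s_i)\leq r$.
By the choice of $S$ we have $r_i\leq f(s_i)$, so this mark is at distance
$r_i+r-f(s_i)\leq r$ from the point.
The point therefore has height exactly $r$, and $[m,o]$ contributes
$\sqrt\lambda$ to $\Psi(T')$.

We can now estimate $\Delta=\Psi(T)-\Psi(T')$.
Write $a=\sqrt A$, $b=\sqrt B$ and $\sigma=\sqrt S$.
We have $h(z(s))\geq s$ on $[0,A]$ and $h(z(s))\geq D-s$ on $[A,D]$.
So the parts of $P$ with parameters in $[0,S]$ and $[A,D]$ contribute at most
$\sigma$ and $b$ to $\Psi(T)$, and the part with parameters in $[S,A]$
contributes some $J\leq a-\sigma$.
By \eqref{heights}, $T'\setminus Y$ contributes at least as much to $\Psi(T')$ as
$T\setminus P$ does to $\Psi(T)$.
Also by \eqref{heights}, if $E>0$ then $[u,w]$ contributes at least $(E'/E)J$.
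Since $E=a^2-\sigma^2$ and $E'\leq E$, we obtain
\begin{equation}\label{delta}
\Delta\leq b+\sigma-\sqrt\lambda+\frac{E-E'}{a+\sigma},
\end{equation}
where the last term is omitted if $E=0$.

Suppose first that $\lambda=f(A)-pE$, as is always the case when $E=0$.
Then $E'=E$.
If $E>0$, the inequalities $f(A)\geq p^2a^2$ and $\lambda\geq p^2\sigma^2$ give
$$\sqrt{f(A)}-\sqrt\lambda=\frac{pE}{\sqrt{f(A)}+\sqrt\lambda}
 \leq\frac E{a+\sigma}=a-\sigma.$$
If $E=0$, both $\sqrt{f(A)}-\sqrt\lambda$ and $a-\sigma$ vanish.
In either case \eqref{delta} gives $\Delta\leq a+b-\sqrt{p^2a^2+q^2b^2}$, and
\eqref{loss} follows from lemma \ref{numlm}.

Otherwise $\lambda=p^2S$ and $E>0$.
Then $E'=(p^2+q^2)E+2q^2B$, and \eqref{delta} becomes
$$\Delta\leq b+q\sigma+2pq(a-\sigma)-\frac{2q^2b^2}{a+\sigma}.$$
By the arithmetic-geometric mean inequality,
$2q^2b^2/(a+\sigma)\geq qb-(a+\sigma)/8$.
Using also $\sigma\leq a$, we get
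$$\Delta\leq pb+\bigl(2pq+\tfrac18\bigr)a+2\bigl(q-\tfrac14\bigr)^2\sigma
 \leq pb+\bigl(q+\tfrac14\bigr)a.$$
Since $q/2\leq pq\leq1/4$,
$$p^2+\bigl(q+\tfrac14\bigr)^2=1-2pq+\tfrac12q+\tfrac1{16}
 \leq 1-pq+\tfrac1{16}\leq\tfrac{13}{12}(1-pq).$$
Finally $13/12<\gamma^{-2}$, because $16\sqrt2<23$.
As $a^2+b^2=D$, the Cauchy--Schwarz inequality gives \eqref{loss}.
\end{proof}

\begin{theorem}\label{treeth}
Every marked tree $T$ satisfies
$L(X_T)\geq\gamma\bigl(\Psi(T)-\sqrt{h(T)}\bigr)$.
\end{theorem}
\begin{proof}
We use induction on the number $N$ of marks.
If $N=1$, then $T$ is the path from the mark to the root, and both sides are
zero.

Let $N\geq2$.
Apply lemma \ref{mergelm} to $X_T=(\vx_1,\dots,\vx_N)$, and put
$\vm=p\vx_1+q\vx_2$.
With the same numbering and the same $p,q$, take $D$ and $T'$ from lemma
\ref{treelm}.
In a Hilbert space,
$$\norm{\vm-\vx_i}^2=p\norm{\vx_1-\vx_i}^2+q\norm{\vx_2-\vx_i}^2
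 -pq\norm{\vx_1-\vx_2}^2.$$
So by \eqref{model}, \eqref{dist1} and \eqref{dist2}, no distance in $X_{T'}$
exceeds the corresponding distance in $(\vm,\vx_3,\dots,\vx_N)$.
By lemma \ref{mergelm}, \eqref{mono} and the induction hypothesis,
\begin{align*}
L(X_T)&\geq\sqrt{(1-pq)D}+L(X_{T'})\\
 &\geq\sqrt{(1-pq)D}+\gamma\bigl(\Psi(T')-\sqrt{h(T')}\bigr).
\end{align*}
Now use \eqref{loss} and $h(T')\leq h(T)$.
\end{proof}

To pass to an arbitrary finite set we apply theorem \ref{treeth} to its single
linkage tree, which records how the edges of a minimal spanning tree join the
points into clusters \cite{GR}.
This proves the conjecture of Chung and Gilbert, with an additional positive
term.

\begin{theorem}\label{mainth}
Let $X$ be a finite set of at least two points in a Hilbert space, and let $t$ be
the length of a longest edge in a minimal spanning tree of $X$.
Then
\begin{equation}\label{mainineq}
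L(X)\geq\rho_\infty M(X)+\bigl(\rho_\infty-\tfrac12\bigr)t .
\end{equation}
Moreover, $\rho_\infty\leq\rho(\ell_2^n)\leq(1+2/n)\rho_\infty$ for all $n\geq1$,
and every infinite-dimensional Hilbert space has Steiner ratio
$\rho_\infty=\sqrt3/(4-\sqrt2)$.
\end{theorem}
\begin{proof}
Let $X=\{\vx_1,\dots,\vx_N\}$, and fix a minimal spanning tree, with edge lengths
$t_1\leq\dots\leq t_{N-1}=t$.
Put $R=t^2/2$.
For $0\leq r\leq R$ let $F_r$ be the forest on $X$ formed by the edges with
$t_k^2/2\leq r$.
In $X\times[0,R]$ identify $(\vx,r)$ with $(\vy,r)$ whenever $\vx$ and $\vy$ are
in the same component of $F_r$.
The result is a marked tree $T$, with its root at level $R$ and marks
$v_i=(\vx_i,0)$.

Let $t_{ij}$ be the largest edge length on the path from $\vx_i$ to $\vx_j$ in
the spanning tree.
Then $d(v_i,v_j)=t_{ij}^2$.
Also $t_{ij}\leq\norm{\vx_i-\vx_j}$, since otherwise exchanging that edge for
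$\vx_i\vx_j$ would shorten the spanning tree.
By \eqref{model} and \eqref{mono}, $L(X)\geq L(X_T)$.

The points of $T$ at level $r$ have height $r$, and there are
$1+|\{k\mid t_k^2/2>r\}|$ of them.
Therefore $h(T)=R$ and
$$\Psi(T)=\sqrt R+\sum_{k=1}^{N-1}\frac{t_k}{\sqrt2}=\frac{t+M(X)}{\sqrt2}.$$
Theorem \ref{treeth} now gives $L(X)\geq\gamma M(X)/\sqrt2=\rho_\infty M(X)$,
which is the conjectured inequality.

For the additional term, take a shortest network connecting $X_T$ inside its
convex hull, and let $\delta$ be the distance from the origin to the union of its
edges.
Let $T_K$ consist of $K$ copies of $T$ with their roots identified.
We can connect $X_{T_K}$ by joining $K$ copies of this network to the origin, so
theorem \ref{treeth} gives
$$K\bigl(L(X_T)+\delta\bigr)\geq\gamma\bigl(K\Psi(T)-\sqrt R\bigr).$$
Letting $K\to\infty$, we obtain $L(X_T)\geq\rho_\infty(M(X)+t)-\delta$.

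Deleting a longest edge of the spanning tree splits $X$, and hence $X_T$, into
two parts.
The two parts of $X_T$ are orthogonal to each other and consist of vectors of
norm $\sqrt R$.
The vectors of $X_T$ are linearly independent, since the marks are distinct
leaves.
Thus some linear functional is $0$ on one part and $1$ on the other.
It takes the value $1/2$ somewhere on the network.
That point is $(\vy_1+\vy_2)/2$ with $\vy_1,\vy_2$ in the convex hulls of the two
parts, so $\delta\leq\sqrt{R/2}=t/2$.
This proves \eqref{mainineq}.

Finally, let $N$ be the largest power of $2$ not exceeding $n+1$.
Then $N-1\geq n/2$, and the simplex of theorem \ref{simplexth} has a congruent
copy in $\ell_2^n$.
Hence $\rho(\ell_2^n)\leq(1+2/n)\rho_\infty$.
An infinite-dimensional Hilbert space contains every $\ell_2^n$, which gives the
last assertion.
\end{proof}

By theorems \ref{simplexth} and \ref{mainth}, the infimum of
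$L(X)/M(X)-\rho_\infty$ over sets of at most $N$ points in Hilbert space lies
between $1/(6(N-1))$ and $2\rho_\infty/(N-1)$.
In particular, no finite set attains $\rho_\infty$.

The space containing $X$ entered the proof of \eqref{mainineq} only through the
extension of a $1$-Lipschitz map from $X$ to a Euclidean space.
Lang and Schroeder \cite{LS} proved that such extensions exist on every geodesic
metric space whose triangles satisfy Alexandrov's comparison condition for
non-negative curvature.
So \eqref{mainineq} holds in these spaces too, and in particular on every
complete connected Riemannian manifold of non-negative sectional curvature.

We now let the norm vary.
In the plane the least Steiner ratio is $2/3$ \cite{GDG}.
In $\ell_1^n$ the star joining the origin to the points $\pm\ve_i$ has length
$2n$, while a minimal spanning tree of these $2n$ points has length $4n-2$.
Thus $\rho(\ell_1^n)\leq n/(2n-1)$, as observed in \cite{GH}.
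The edges of this star have the norming functionals $\pm\ve_i\in\ell_\infty^n$,
which form the extremal family of \cite[theorem 3]{Sw}.
So the least Steiner ratio in dimension $n$ tends to $1/2$.
For the largest, Dvoretzky's theorem and theorem \ref{simplexth} give an upper
bound, and theorem \ref{mainth} shows that this bound is sharp.

\begin{theorem}\label{rangeth}
The Steiner ratios of the $n$-dimensional Minkowski spaces form an interval
$[\rho_n^-,\rho_n^+]$, where
$$\lim_{n\to\infty}\rho_n^-=\frac12\qquad\text{and}\qquad
  \lim_{n\to\infty}\rho_n^+=\frac{\sqrt3}{4-\sqrt2}.$$
A number is the Steiner ratio of an infinite-dimensional Banach space iff it lies
in $[1/2,\sqrt3/(4-\sqrt2)]$.
\end{theorem}
\begin{proof}
The Steiner ratio is continuous in the Banach--Mazur distance, and the isometry
classes of $n$-dimensional spaces form a compact connected set.
So the ratios form a closed interval.
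We have already seen that $\rho_n^-\to1/2$.
By theorem \ref{mainth}, $\rho_n^+\geq\rho(\ell_2^n)\geq\rho_\infty$.
Given $k$ and $\varepsilon$, Dvoretzky's theorem shows that
$$\rho(V)\leq(1+\varepsilon)\rho(\ell_2^k)\leq(1+\varepsilon)(1+2/k)\rho_\infty$$
for every $V$ of sufficiently large or infinite dimension.
Hence $\rho_n^+\to\rho_\infty$, and $\rho(V)\in[1/2,\rho_\infty]$ whenever $V$ is
infinite-dimensional.

The sequence spaces $\ell_1$ and $\ell_2$ attain the two endpoints.
For each $n$, choose an equivalent norm $\Phi$ on $\ell_2$ for which some
subspace is isometric to $\ell_1^n$.
As $\tau$ runs from $0$ to $1$, the Steiner ratio of the norm
$(1-\tau)\norm{\cdot}+\tau\Phi$ moves continuously from $\rho_\infty$ to a value
of at most $n/(2n-1)$.
Thus every intermediate value occurs.
\end{proof}

We do not know the order of magnitude of $\rho(\ell_2^n)-\rho_\infty$.
The passage from $X$ to $X_T$ discards the dimension, so our argument gives no
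positive lower bound for this difference.

\end{document}
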